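# The number of waves in a planar sandpile avalanche has tail exponent one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add a grain at the origin of the stationary Abelian sandpile on $\mathbb Z^2$. We prove that the avalanche reaches distance $r$ with probability at most $Ce^{-c\sqrt{\log r}}$. The best previous bound was an unspecified negative power of $\log r$. We deduce that the number $N$ of waves satisfies $\mathbb P(N\ge n)\le C(\log n)^2/n$, and that $\mathbb EN^\theta<\infty$ exactly when $\theta<1$. The proof constructs a statistic of the heights that locates the sink and is nearly conserved by each wave.

## 1. Introduction

Write $|x|$ for the maximum norm, $B_m=\{x\in\mathbb Z^2:|x|\le m\}$, and $B_m(z)=z+B_m$. In the Abelian sandpile [BTW, D], a site with at least four grains topples by sending one grain to each neighbour. Let $\nu_L$ be the uniform measure on recurrent sandpiles in $B_L$. Let $\nu$ be its translation-invariant limit as $L\to\infty$ [AJ].

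Add a grain at the origin and let $u(x)$ be the number of topplings at $x$. Put
$$R=\sup\{|x|:u(x)>0\},\qquad N=u(0),$$
with $R=0$ if nothing topples.

The avalanche splits into $N$ *waves*. In each wave the origin topples once and all other sites are then stabilized. Waves correspond to two-component spanning forests [IKP], and Kassel, Kenyon and Wu [KKW] used this to compute the mean size of a wave. The main difficulty in two dimensions is to pass from one wave to the whole avalanche, because a large avalanche has many dependent waves.

**Previous results.** Avalanches are finite for $d\ge3$ [JR]. Their exponents were determined by Hutchcroft [H] for $d\ge5$, and announced by Li, Liu and Shiraishi [LLS] for $d=3$.

For $d=2$, Bhupatiraju, Hanson and Járai [BHJ] proved that $\nu(R\ge r)\ge r^{-3/4+o(1)}$ and $\nu[N]=\infty$. Finiteness remained open until Bou-Rabee [BR] proved
$$\nu(R\ge r)\le C(\log r)^{-\alpha}\quad\text{for some }\alpha>0 .$$
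The scaling theory of [MD, PKI] predicts a power law for $R$, and $\nu(N\ge n)\approx 1/n$.

**Theorem 1.** *There are $c,C>0$ such that, for all $r\ge2$,*
$$\nu(R\ge r)\le Ce^{-c\sqrt{\log r}}.$$
*The same bound holds for $\nu_L$, uniformly in $L$.*

**Theorem 2.** *There are $c,C>0$ such that, for all $n\ge2$,*
$$c\log n\le \nu[\min(N,n)]\le C(\log n)^2 .$$
*Consequently*
$$\nu(N\ge n)\le \frac{C(\log n)^2}{n},\qquad \limsup_{n\to\infty}\frac{\log\nu(N\ge n)}{\log n}=-1,$$
*and for $\theta>0$ we have $\nu[N^\theta]<\infty$ if and only if $\theta<1$.*

To my knowledge, this is the first tail exponent of a complete avalanche on $\mathbb Z^2$ to be identified rigorously. I do not prove a power-law upper bound for $R$, or a pointwise lower bound for the tail of $N$.

**Method.** Just before a wave that covers $B_r$, the heights in $B_r$ are distributed as a recurrent sandpile whose sink is at the origin. At the start of the avalanche, the sink is far away. We construct a test that distinguishes these two situations and that a single wave can hardly change. There are three ingredients.

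1. We count *diodes*, which are local patterns that transmit topplings in one direction only. Their mean direction detects the position of the sink (Sections 4 and 5).
2. The changes that one wave makes to the diode counts in disjoint squares are exactly orthogonal. They also vanish away from the boundary of the wave (Sections 4 and 6).
3. The raw counts are too noisy by a logarithmic factor. Averaging over patterns that are indistinguishable from outside a square removes almost all this noise and preserves the first two properties (Sections 6 and 7).

Constants $c,C$ are positive, absolute, and may change from line to line. The Laplacian is $\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$. Distances between laws are in total variation.

## 2. Burning and waves

A *network* is a finite connected multigraph with a nonempty set of *roots*. Its Green function $G$ is the inverse of $\Delta$ with zero values at the roots. Give each non-root vertex one of two types.

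- A *threshold vertex* $x$ has a label $\xi(x)\in\{0,\dots,\deg x-1\}$. It burns when more than $\xi(x)$ of its edges lead to burnt vertices.
- An *arrow vertex* is labelled by one of its edges, called its arrow. It burns when the other end of that edge is burnt.

A labelling is *admissible* if a fire started at the roots burns every vertex. We always use the uniform measure on admissible labellings.

With thresholds only, admissibility says that $\eta=\deg-1-\xi$ is a recurrent sandpile [D]. We therefore regard $\nu_L$ and $\nu$ as laws of $\xi$. The network for $\nu_L$ is $B_L$ with its exterior wired to a root $s$.

With arrows only, we obtain the uniform spanning tree $T$, with the roots identified, oriented towards the root. The *past* of a set consists of the vertices whose path to the root meets that set.

An *exploration* starts with the roots burnt. It repeatedly queries a new edge from a burnt vertex to an unburnt vertex $x$, chosen according to the earlier answers. The answer is yes if the edge is the arrow of $x$, or if it is the $(\xi(x)+1)$st edge queried into $x$. After a yes, $x$ is declared burnt.

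The next lemma is a form of the burning bijection [MD, JW]. It is also the equivalence between threshold and live-edge models in [KKT].

**Lemma 3.** *The number of admissible labellings does not depend on the types. If two assignments of types agree on a set $X$, then they give the same joint law to the labels on $X$ and the transcript of any exploration.*

*Proof.* Continue the exploration until no query is possible. The labelling is admissible exactly when everything has burnt.

Fix the labels on $X$, and choose the others independently and uniformly. Suppose that an unburnt $x\notin X$ has already received $j$ queries. Given the transcript so far, the next query into $x$ is answered yes with probability $1/(\deg x-j)$, whatever its type. So the law of the full transcript is the same for both assignments. Now condition on everything burning. ∎

Next, give the wired box the two roots $0$ and $s$. Let $W$ be the set burnt by a fire started at $0$ alone; thus $0\in W$ and $s\notin W$. The *wave map* $\tau$ leaves arrows unchanged and replaces the thresholds by
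$$\tau\xi=\xi+\Delta 1_W .$$

**Lemma 4.** *For any types and any fixed arrows, $\tau$ permutes the admissible threshold labellings.*

*Proof.* No arrow crosses between $W$ and its complement. A threshold in $W$ increases by its number of edges to $W^c$. A threshold in $W^c$ decreases by its number of edges to $W$, and stays nonnegative.

In $\tau\xi$, a fire from $s$ alone therefore burns exactly $W^c$. Lighting $0$ then burns $W$. So $\tau\xi$ is admissible, and it determines $W$ and hence $\xi$. ∎

Let $\mu$ be the uniform probability measure on this two-root network with thresholds only. It is $\tau$-invariant. By Lemma 3, $W$ has the law of the component of $0$ in a uniform two-component forest separating $0$ from $s$. The number of these forests, divided by the number of spanning trees, is $G_L(0,0)\le C\log L$ [KKW]. Here $G_L$ is the Green function with the single root $s$.

For a recurrent $\eta$, let $\xi_0=3-\eta$ off the origin, and let $\xi_k=\tau^k\xi_0$. The waves of the avalanche are $W(\xi_0),\dots,W(\xi_{N-1})$.

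The map $(\eta,k)\mapsto\xi_k$, for $0\le k<N$, is injective [IKP, BHJ]. Indeed, the origin has height four before each wave, so $\xi_k$ determines the final stable state. This determines $\eta$, since adding a grain permutes the recurrent states. The topplings performed so far, and hence $k$, are then determined as well. Thus, for every $f\ge0$,
$$\nu_L\Big[\sum_{k<N}f(\xi_k)\Big]\le C(\log L)\,\mu[f].\tag{1}$$

## 3. Locality

Call $B_m$ a *lattice box* of a graph if it is a subgraph and the vertices of $B_{m-1}$ have only their four lattice edges. We need three facts about the unoriented tree $T$. The first two hold in $\mathbb Z^2$ and in every finite connected graph with lattice box $B_m$, for $1\le\rho\le m/2$.

**(T1)** *Given the edges not in $B_m$, the law of $T\cap B_\rho$ is within $C(\rho/m)^2$ of its law in $\mathbb Z^2$.*

Both laws lie stochastically between the wired and free trees of $B_m$ [LP, Chapters 4 and 10]. By monotone coupling, it suffices to show that the wired and free probabilities of an edge of $B_{m/2}$ differ by $O(m^{-2})$. These probabilities are effective resistances. Cutting off the planar dipole potential in the Dirichlet principle shows that the wired resistance is at least $\frac12-Cm^{-2}$. By planar duality, the free resistance is at most $\frac12+Cm^{-2}$.

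**(T2)** *With probability at least $1-C(\rho/m)^c$:*

*(a) all vertices of $B_\rho$ are connected in $T\cap B_m$;*

*(b) no path of $T\cap B_m$ with both ends on the boundary of $B_m$ meets $B_\rho$.*

In $\mathbb Z^2$, part (a) follows from the comparison of intrinsic and Euclidean balls in [BM, Theorem 1.1 and Lemma 2.1]. Part (b) follows from (a) for the dual tree, which has the same law. For other graphs, apply this with outer radius $\sqrt{\rho m}$ and use (T1).

If $B_m$ contains no root, then (b) implies that the past of $B_\rho$ lies in $B_{m-1}$. This past is then the set of vertices that $B_\rho$ separates from the boundary in $T\cap B_m$.

Call a vertex $w$ an *$\ell$-touch* if there are a path of $T$ through $w$ and a path of the dual tree through a face at $w$, with all four endpoints at distance at least $\ell$ from $w$. This event depends only on the edges in $B_{\ell+2}(w)$.

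**(T3)** *In $\mathbb Z^2$, for each fixed $M$, the probability that $B_{M\ell}$ contains an $\ell$-touch tends to zero as $\ell\to\infty$.*

Schramm [S] proved that, in every subsequential scaling limit, the trunk and the dual trunk are almost surely disjoint. The trunk is the union of the limiting tree paths with their endpoints removed. If (T3) failed, compactness would give a common point with positive probability.

The next lemma transfers locality to sandpiles. For related convergence rates, see [GJ].

**Lemma 5.** *Consider a threshold network with lattice box $B_{M\rho}$.*

*(a) If this box contains no root, the law of $\xi|_{B_\rho}$ is within $CM^{-c}$ of its law under $\nu$.*

*(b) Suppose that the box contains no root, or that its centre is the only root of the network. Then the joint law of the labels in $B_\rho$ and the labels outside $B_{M\rho}$ is within $CM^{-c}$ of the product of its marginals.*

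*Proof.* Put $\rho_i=M^{i/4}\rho$. Below, "typically" means outside an event of probability $CM^{-c}$.

If the box has no root, let $Z\subset Z'$ be the sets left unburnt when the fire may not enter $B_\rho$ and $B_{\rho_3}$, respectively. If the centre is the root, let $Z\subset Z'$ be the sets burnt when the fire is confined to $B_{\rho_1}$ and $B_{\rho_3}$.

In both cases, prescribing $(Z,Z')$ and requiring admissibility imposes separate conditions on the labels in $Z$, in $Z'\setminus Z$, and outside $Z'$. So, given $(Z,Z')$, the labels in $Z$ and those outside $Z'$ are independent. Their laws depend only on $Z$ and only on $Z'$, respectively.

One exploration reveals both sets, so by Lemma 3 we may compute their law using $T$. In the first case they are the pasts of the two boxes. In the second they are the components of the centre in $T\cap B_{\rho_1}$ and $T\cap B_{\rho_3}$.

By (T2), typically $B_\rho\subset Z\subset Z'\subset B_{M\rho}$, and $Z$ agrees with a function of $T\cap B_{\rho_1}$. Also, $Z'$ typically agrees with a function of the edges not in $B_{\rho_2}$. In the second case, that function is the set of vertices joined to $B_{\rho_2}$ in $T\cap B_{\rho_3}$. Now (T1) gives (b).

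In the first case, neither the function describing $Z$ nor the conditional law of the labels on a typical $Z$ depends on the network. So (T1) also gives (a). ∎

## 4. Diodes and an exact conservation law

Diodes are familiar from sandpile circuits [MN]. We need one that is insulated from its surroundings.

Let $Q=B_3$, $p=(-4,0)$ and $q=(4,0)$. The *wire* consists of
$$(-3,0),\ (-2,0),\ (-1,0),\ (0,0),\ (-1,1),\ (0,1),\ (1,1),\ (2,1),\ (2,0),\ (3,0).$$
Give $(0,1)$ threshold $1$, and give the other wire vertices threshold $0$. Order the remaining set $I\subset Q$ lexicographically, and put
$$\xi(x)=3-\#\{\text{neighbours of }x\text{ that come later in }I\},\qquad x\in I.$$
Call this pattern $D^+$.

A vertex of $I$ can burn only after all its neighbours, other than the later ones in $I$, have burnt. Indeed, the first vertex to violate this would need a burnt later neighbour, which would itself have violated it. So $I$ never helps to ignite a vertex outside $I$. Once all its outside neighbours are burnt, $I$ burns completely.

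Fire from $p$ burns the whole wire. Fire from $q$ stops at $(0,1)$, which needs two burnt neighbours.

There is a corresponding event $\hat D^+$ for arrows. It says that:

- the arrows of $Q$ form a fixed tree directed towards $(-3,0)$, whose arrow points to $p$;
- no vertex outside $Q$, except possibly $q$, points into $Q$.

The preceding observations prove the following lemma.

**Lemma 6.** *Fix the labels outside $Q$. Suppose that $Q$ contains no root and that all outside neighbours of $Q$ are arrow vertices. Completing the labelling by $D^+$ is admissible if and only if completing it by the fixed tree is admissible and satisfies $\hat D^+$. In that case, a fire from any set of roots burns the same vertices outside $Q$ in both completions.* ∎

Let $D^-$ and $\hat D^-$ be the mirror images in the vertical axis.

Partition $\mathbb Z^2$ into *cells*, the translates of $[0,16)^2$ by $16\mathbb Z^2$. Index cells by their centres $y\in(8,8)+16\mathbb Z^2$, and translate the patterns to $y$. Define
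$$F_y=1_{D_y^+}-1_{D_y^-},\qquad \hat F_y=1_{\hat D_y^+}-1_{\hat D_y^-}.$$
From now on, a *square* is a square union of cells whose side is a power of two. For a square $Y$, put $F_Y=\sum_{y\in Y}F_y$, and define $\hat F_Y$ likewise. All cells we use contain no root and have their full lattice neighbourhoods.

**Lemma 7.** *Change a union $X$ of cells from thresholds to arrows. The joint law of $(F_y)_{y\in X}$ and the labels outside $X$ before the change equals that of $(\hat F_y)_{y\in X}$ and those labels after the change.*

*Proof.* Prescribe the outside labels, and prescribe diodes in some distinct cells. By Lemma 3, we may turn all other vertices of $X$ into arrows. By Lemma 6, we may then replace the diodes one at a time without changing the number of admissible labellings. Inclusion–exclusion gives the joint law. ∎

**Proposition 8.** *If $h$ depends only on the labels outside the cell of $y$, then*
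$$\mu\big[F_y\,(h\circ\tau-h)\big]=0 .$$

*Proof.* We treat $D_y^+$ and $D_y^-$ separately. Write $Q_y=y+Q$. The function $h\circ\tau$ is determined by the labels outside the cell and by $W\setminus Q_y$.

The set $W$ is revealed by an exploration. By Lemma 3, we may therefore turn the part of the cell outside $Q_y$ into arrows. By Lemma 6, we may then replace the diode by its arrow version.

The diode event now depends only on arrows. Given these arrows, $h\circ\tau-h$ sums to zero by Lemma 4. ∎

## 5. Moments of the diode counts

For directed edges $e_i=(e_i^-,e_i^+)$ with distinct tails, the directed matrix-tree theorem gives
$$\mathbb P(e_1,\dots,e_k\text{ are arrows})=\det[\mathcal K(e_i,e_j)],\qquad \mathcal K(e,f)=G(e^-,f^-)-G(e^+,f^-).\tag{2}$$
Every function of finitely many arrows is a linear combination of the indicators of such events.

Let $a$ be the potential kernel, normalized by $\Delta a=-\delta_0$. By [LL],
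$$a(x)=\tfrac1{2\pi}\log\|x\|_2+\text{const}+O(|x|^{-2}).$$
Write $v(x)=x/(2\pi\|x\|_2^2)$ for the gradient of the leading term. In the plane, with the root at infinity, the kernel in (2) is
$$\mathcal K_0(e,f)=a(e^+-f^-)-a(e^--f^-).$$

Call a network an *$r$-network* if $B_r$ is a lattice box and $0$ is the only root in that box. In such a network, for edges in $B_{r/2}$,
$$\mathcal K(e,f)=\mathcal K_0(e,f)-\chi(f^-)\big(a(e^+)-a(e^-)\big)+O(r^{-1}\log r).\tag{3}$$
Here $\chi(z)$ is the probability that $0$ is the first root hit by a random walk from $z$.

To prove (3), note that $G(\cdot,z)+a(\cdot-z)-\chi(z)a(\cdot)$ is harmonic in $B_{r-1}$. It is $O(\log r)$ on $B_r$, because $G(\cdot,z)$ is at most the effective resistance between $z$ and $0$. The gradient estimate for harmonic functions now applies.

Let $f$ be a function of the arrows in one cell. By (2), its mean is a polynomial in the kernel entries of that cell. Add $t\cdot(e^+-e^-)$ to every entry in row $e$ of $\mathcal K_0$, where $t\in\mathbb R^2$. This perturbation has rank one, so it changes the polynomial by $b(f)\cdot t$ for some vector $b(f)$.

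In the plane, an entry with row $e$ in cell $y$ and column in another cell $y'$ equals
$$v(y-y')\cdot(e^+-e^-)+O(|y-y'|^{-2}).$$
Expanding the two-by-two block determinants therefore gives
$$\operatorname{Cov}(f_y,f_{y'})=\big(b(f)\cdot v(y-y')\big)^2+O(|y-y'|^{-3}).\tag{4}$$
By mirror antisymmetry, $\hat F$ has mean zero in the plane, and $b(\hat F)=(-b_0,0)$ for some $b_0$.

**Lemma 9.** *Work under $\nu$, or in an $r$-network with all cells in $B_{r^{1/3}}$.*

*(a) If $Y$ is a square of side $\rho$ at distance at least $\rho$ from the roots, then $\mathbb EF_Y^4\le C\rho^4(\log\rho)^2$.*

*(b) Under $\nu$, or if $0$ is the only root, $|\operatorname{Cov}(F_y,F_{y'})|\le C|y-y'|^{-2}$ for $y\ne y'$.*

*(c) We have $\nu[F_y]=0$. If $0$ is the only root, then $\mathbb EF_y=b_0v_1(y)+O(|y|^{-2})$, where $b_0>0$.*

*Proof.* By Lemma 7 we may work with $\hat F$.

(a) Put $\gamma(y,y')=(1+|y-y'|)^{-1}$, a matrix indexed by the cells of $Y$. By (3), entries between cells are bounded by $C\gamma$, and $|\mathbb E\hat F_y|\le C/\rho$.

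Consider the joint cumulant of powers of $\hat F$ in $j\ge2$ distinct cells. In the permutation expansion of (2), it retains only the terms whose between-cell entries connect all $j$ cells. These entries form a connected balanced directed graph, which has an Euler tour. Since $\gamma(y,z)\gamma(z,y')\le\gamma(y,y')$, we may shorten this tour to a cycle that visits each cell once. Summed over positions, the absolute cumulant is thus at most
$$C\operatorname{tr}\gamma^j\le C\|\gamma\|_{\rm op}^{j-2}\|\gamma\|_{\rm HS}^2\le C\rho^j\log\rho .$$

Now expand $\mathbb E\hat F_Y^4$, group equal cells, and write each moment in terms of cumulants. A block using $m$ of the four factors contributes $O(\rho^m)$ if it has one cell, and $O(\rho^m\log\rho)$ otherwise. At most two blocks have more than one cell.

(b) Under $\nu$, this follows from (4). If $0$ is the only root, then $\chi=1$. By (3), an entry with row in $y$ and column in $y'$ is at most
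$$C\big(|v(y-y')-v(y)|+|y|^{-2}+|y-y'|^{-2}\big)\le\frac{C|y'|}{|y|\,|y-y'|}.$$
Each term of the covariance contains an entry in each direction. Their product is $O(|y-y'|^{-2})$.

(c) The expansion follows from (3) and the definition of $b$. It holds for a diode centred at any lattice point far from $0$. It remains to show that $b_0>0$.

Place the diode at $y=(n,0)$. Take for the network a very large free box $H$ centred at $y$, rooted at $0$. Let $H'=H\setminus Q_y$, with Green function $G'$, and write $\kappa$ for the number of spanning trees.

The event $\hat D^+_y$ counts the oriented trees of $H'$ with one extra directed edge $q\to p$ allowed. Their number is $\kappa(H')(1+G'(q,q)-G'(p,q))$. Hence
$$\mathbb EF_y=\frac{\kappa(H')}{\kappa(H)}\big(G'(q,q)-G'(p,p)\big).$$
The ratio is bounded below. Indeed, it is the probability that $T$ omits a fixed finite set of edges, each of which lies on a cycle of bounded length after the others are deleted.

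The difference equals $2\psi(0)$, where $\psi$ is the potential of a unit current from $p$ to $q$ in $H'$, normalized to be odd under the mirror symmetry. To the left of the mirror, $\psi$ is the Green function from $p$ killed on the mirror line. Killing also on the line $x_1=n-3$, and using the half-plane Green function, gives $\psi(0)\ge c/n$. So $b_0>0$. ∎

For a square $Y$ of arrow vertices, let $\mathcal T_Y$ be the union of the oriented paths from its boundary vertices, stopped on leaving $Y$. Given $\mathcal T_Y$ and the labels outside $Y$, the remaining arrows form a wired uniform tree in $\Omega=Y\setminus\mathcal T_Y$. Let $\hat F_Y^*$ be the corresponding conditional expectation of $\hat F_Y$. It is a function of $\mathcal T_Y$ alone.

**Lemma 10.** *In the plane, $\mathbb E(\hat F_Y^*)^2\le C\rho^2$ for a square $Y$ of side $\rho$.*

*Proof.* Let $A_Y$ be the sum of the horizontal displacements of the arrows in $Y$. It has mean zero, and for a single cell $b(A)=(512,0)$. Thus $\hat F+(b_0/512)A$ has $b=0$. By (4), its sum over $Y$ has second moment $O(\rho^2)$. So it suffices to bound the variance of $\mathbb E[A_Y\mid\mathcal T_Y]$.

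Summing (4) gives
$$\mathbb EA_Y^2\le\pi^{-1}\rho^2\log\rho+C\rho^2 .$$

Generate the tree in $\Omega$ by Wilson's algorithm [W]. Erased loops have zero displacement. Hence the total displacement of the arrows equals that of all the random-walk steps. Each step has horizontal variance $1/2$, and the expected number of steps from $x$ is $4G_\Omega(x,x)$. By Wald's identity,
$$\operatorname{Var}(A_Y\mid\mathcal T_Y)=2\sum_{x\in\Omega}G_\Omega(x,x)\ge\pi^{-1}\sum_{x\in Y}\log\big(1+\operatorname{dist}(x,\mathcal T_Y)\big)-C\rho^2 .$$

Let $d_x$ be the distance from $x$ to the boundary of $Y$. By (T2)(b), the logarithm in the last sum has mean at least $\log(1+d_x)-C$. The mean conditional variance is therefore at least $\pi^{-1}\rho^2\log\rho-C\rho^2$. Subtracting it from $\mathbb EA_Y^2$ proves the lemma. ∎

## 6. Averaged counts

Let $Y$ be a square. Consider the threshold labellings of $Y$ that burn completely when everything outside $Y$ is burnt.

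The *response* of such a labelling records, for each set of outside neighbours that is lit, which boundary vertices of $Y$ burn when the fire spreads within $Y$. Two labellings belong to the same *class* if they have the same response. Define
$$F_Y^*=\text{the average of }F_Y\text{ over the class of }\xi|_Y .$$
This is a function of $\xi|_Y$ alone, and it does not depend on the network.

Changing $\xi|_Y$ within its class preserves admissibility. For a fire started outside $Y$, it also preserves the burnt set outside $Y$ and on the boundary of $Y$. So in every network, $F_Y^*$ is the conditional expectation of $F_Y$ given the class and the outside labels. For disjoint squares $Y,Y'$, it follows that
$$\mathbb EF_Y^*=\mathbb EF_Y,\qquad \mathbb E[F_Y^*F_{Y'}^*]=\mathbb E[F_YF_{Y'}],\qquad \|F_Y^*\|_4\le\|F_Y\|_4 .\tag{5}$$

**Proposition 11.** *For disjoint squares, the increments $X_Y=F_Y^*\circ\tau-F_Y^*$ are orthogonal in $L^2(\mu)$.*

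*Proof.* The increment $X_{Y'}$ is determined by the labels outside $Y$ and the class in $Y$. Hence
$$\mu[F_Y^*X_{Y'}]=\mu[F_YX_{Y'}]=0$$
by Proposition 8. By $\tau$-invariance,
$$\mu[X_YX_{Y'}]=-\mu[F_Y^*X_{Y'}]-\mu[F_{Y'}^*X_Y]=0 .\qquad∎$$

By (4), the raw count $F_Y$ has variance of order $\rho^2\log\rho$. The next section proves that averaging removes almost all of this logarithm.

**Proposition 12.** *For a square $Y$ of side $\rho$, the quantity $V(\rho)=\rho^{-2}\nu[(F_Y^*)^2]$ is at most $C\log\log\rho$.*

## 7. Proof of Proposition 12

The key point is that, with probability bounded below, the middle of a square has no effect on its response.

**Lemma 13.** *There is a constant $K$ with the following property. For all large $\rho$, and all sufficiently large $L$, there is an event $\mathcal A$ with $\nu_L(\mathcal A)\ge\frac12$ that is determined by the labels outside $B_\rho$. On $\mathcal A$, these labels also determine the class of every square $Y\supset B_{K\rho+1}$.*

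*Proof.* Let $U_x$ be the set left unburnt when the vertex $x$ is forbidden to burn. For arrows, this is the past of $x$. For a set $U$, let $U^\circ$ consist of the vertices of $U$ whose neighbours all lie in $U$.

We choose integers $1<K_1<K$ in Step 4. Put $\Gamma=\{z:|z|=K_1\rho\}$. Call $x$ a *gate* if:

- **(G1)** $B_{K_1\rho}\subset U_x^\circ$ and $U_x\subset B_{K\rho}$;
- **(G2)** a fire started at $x$, and allowed to spread only into $U_x^\circ\setminus B_\rho$, burns all of $\Gamma$.

Let $\mathcal A$ be the event that a gate exists.

**Step 1: a gate hides $B_\rho$.** If $x$ is a gate, changing the labels in $B_\rho$ changes neither $U_x$ nor (G2). So $\mathcal A$ is determined by the outside labels.

Now light any set outside $Y$. No vertex other than $x$ can be the first vertex of $U_x$ to burn. If $x$ does not burn, the fire never reaches $B_\rho$. If $x$ burns, then all of $\Gamma$ burns without help from $B_\rho$, and the labels inside $\Gamma$ have no further effect outside it. In both cases, the response is independent of the labels in $B_\rho$.

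**Step 2: the set of gates has the same law for thresholds and for arrows.** For either type, $x'\in U_x$ implies $U_{x'}\subset U_x$. For $x\ne x'$, the relations $x'\in U_x$ and $x\in U_{x'}$ cannot both hold, since one of the two vertices burns first.

If both vertices are gates, one of these relations must hold. Otherwise, with $x'$ forbidden, we could burn $x$ and then $\Gamma$. This would contradict $\Gamma\subset U_{x'}$. Thus the gates are totally ordered.

Fix distinct $x_1,\dots,x_m$. Let $E$ be the event that all are gates and that $x_{i+1}\in U_{x_i}$ for $i<m$. Explore in $2m$ stages, never querying an edge out of $x_j$ before stage $2j$.

- In stage $2i-1$, make all permitted queries. Let $U_i$ consist of $x_i$ and the vertices that remain unburnt.
- In stage $2i$, make all permitted queries into $U_i^\circ\setminus B_\rho$.

We claim that $E$ holds exactly when the following three conditions hold.

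1. After stage $2i-1$, the vertex $x_i$ is burnt, the later $x_j$ are unburnt, and $U_i$ satisfies (G1).
2. For $i<m$, the vertex $x_{i+1}$ burns in stage $2i$.
3. All of $\Gamma$ burns in stage $2m$.

If these conditions hold, then $U_i=U_{x_i}$. Since these sets decrease, (G2) follows for every $x_i$ by backward induction.

Conversely, $E$ gives $U_i=U_{x_i}$ and conditions 1 and 3. The fire in (G2) from $x_i$ reaches $\Gamma\subset U_{x_{i+1}}$, so it must burn $x_{i+1}$. It does so before burning any later $x_j$. This is condition 2.

So $E$ is determined by an exploration. Lemma 3 and inclusion–exclusion complete Step 2. It remains to find a gate in the tree.

**Step 3: every long tree path has many points far from touches.** We work in the plane. Put $\ell_k=M^k\ell_0$, where $M$ and $\ell_0$ are large integers chosen below.

Call $x$ *$k$-clear* if no $w$ with $\ell_0<|w-x|\le\ell_k$ is a $(|w-x|/2)$-touch. Call $z$ *$k$-bad* if some tree path inside $B_{10\ell_k}(z)$, from $B_{\ell_k}(z)$ to the boundary, has fewer than $2^k$ vertices that are $k$-clear. This event depends only on $B_{12\ell_k}(z)$. Let $\varepsilon_k$ be its probability. Then $\varepsilon_0=0$.

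Suppose that $B_{11\ell_{k+1}}$ has no $(\ell_k/2)$-touch. Then every $k$-clear vertex of $B_{10\ell_{k+1}}$ is $(k+1)$-clear.

Cover each of the four rings $\{z:|z|=2i\ell_{k+1}\}$, $1\le i\le4$, by $CM$ boxes of radius $\ell_k$ centred on the ring. If two rings have no $k$-bad centre, every crossing path has at least $2^{k+1}$ clear vertices. So if $0$ is $(k+1)$-bad, three of the rings have a $k$-bad centre. By (T1) and (T3),
$$\varepsilon_{k+1}\le CM^3\varepsilon_k(\varepsilon_k+CM^{-2})^2+o(1).$$
For fixed $M$, the error tends to zero as $\ell_0\to\infty$, uniformly in $k$.

If $\varepsilon_k\le M^{-2}$, the first term is at most $C'M^{-3}$. Choosing first $M\ge100$ and then $\ell_0$ large, we obtain $\varepsilon_k\le M^{-2}$ for every $k$.

**Step 4: an edge exchange turns a clear point into a gate.** Choose successively large constants $K_1<K_2<K_3<K$. For large $\rho$, choose $k$ with $2K_3\rho<\ell_k\le2MK_3\rho$. By (T2), (T3) and Step 3, the following event $\mathcal E$ has probability at least $0.9$ when $\rho$ and then $L$ are large:

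- the past of $B_\rho$ lies in $B_{K_1\rho-1}$;
- $B_{K_1\rho}$ is connected in $T\cap B_{K_2\rho}$;
- $B_{K_2\rho+1}$ is connected in $T\cap B_{K_3\rho}$;
- the past of $B_{10\ell_k}$ lies in $B_{K\rho}$;
- $B_{K\rho}$ has no $\rho$-touch, and $0$ is not $k$-bad.

On $\mathcal E$, the path $\beta$ from $0$ to $s$ contains at least $2^k$ vertices $x$ that are $k$-clear and satisfy $\ell_k\le|x|\le10\ell_k$. For each of them,
$$B_{K_2\rho+1}\subset U_x\subset B_{K\rho}.$$
Let $w$ be the first vertex of $\beta$ with a neighbour $w'\notin U_x$. It comes no later than $x$, and $|w|>K_2\rho$.

We claim that $|w-x|\le\ell_0$. The edges leaving $U_x$ are dual to a simple cycle. Only one of these edges, the arrow of $x$, lies in $T$. So if $w\ne x$, a dual tree path passes through a face at $w$ and has both ends next to $x$. Together with $\beta$, this makes $w$ a $\min(|w-x|/2,\rho)$-touch. The claim follows because $x$ is clear and there is no $\rho$-touch.

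Form a tree $T'$ by deleting the arrow of $x$ and adding the edge $ww'$. The past of $w$ in $T'$ is the old set $U_x$, so (G1) holds for $w$.

The path from any vertex of $\Gamma$ to $w$ is unchanged and avoids $B_\rho$. It stays in $B_{K_2\rho}$ until it joins $\beta$, and then follows $\beta$. All its vertices before $w$ therefore lie in $U_x^\circ$. So $w$ is a gate of $T'$.

Suppose that $T$ has no gate. The vertices of $\beta$ before $w$ have the same pasts, with the same arrows, in $T$ and $T'$. Hence $w$ is the first gate on the path from $0$ in $T'$. Thus $T'$ determines $w$ and $w'$, and there are at most $4(2\ell_0+1)^2$ choices for the deleted arrow. Counting pairs $(T,x)$ gives
$$2^k\,\mathbb P(\mathcal E,\text{ no gate})\le4(2\ell_0+1)^2 .$$
Since $k\to\infty$ with $\rho$, the lemma follows. ∎

We will use the following elementary estimate. If a square $Y$ is tiled by $m^2\ge4$ equal squares, then
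$$\sum_{y,y'\text{ in different tiles}}|y-y'|^{-2}\le C|Y|\log m ,\tag{6}$$
where $|Y|$ is the number of sites of $Y$.

*Proof of Proposition 12.* We may take $K$ to be a power of two. Let $\sigma$ and $M$ be large powers of two, and put $\rho=M\sigma$. Set
$$Y_0=[-\rho,\rho)^2,\qquad Y=[-2K\rho,2K\rho)^2 .$$
Tile $Y$ by squares $P$ of side $\sigma$, and put
$$S=\sum_{P\subset Y}F_P^*,\qquad S_0=\sum_{P\subset Y_0}F_P^* .$$
We work under $\nu_L$ and omit errors that vanish as $L\to\infty$. By (5), (6) and Lemma 9(b),
$$\mathbb ES^2\le|Y|\big(V(\sigma)+C\log M\big).\tag{7}$$

The class of $Y$ is determined by the class of any one tile and the labels outside that tile. Hence $F_Y^*=\mathbb E[S\mid\text{class of }Y]$.

Let $\mathcal O$ be generated by the labels outside $Y_0$. Then $\mathcal A\in\mathcal O$, and on $\mathcal A$ both $F_Y^*$ and $S-S_0$ are $\mathcal O$-measurable. Therefore
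$$\mathbb E(F_Y^*)^2=\mathbb ES^2-\mathbb E(S-F_Y^*)^2\le\mathbb ES^2-\mathbb E\big[1_{\mathcal A}\operatorname{Var}(S_0\mid\mathcal O)\big].\tag{8}$$

Now change $Y_0$ to arrows, and write $\hat{\mathbb E}$ for the new expectation. Given $\mathcal O$, the families $(F_P^*)$ and $(\hat F_P^*)$ have the same means and the same products in expectation for distinct tiles. Indeed, the stars can be removed as in (5), and then Lemma 7 applies.

Thus their conditional covariance matrices differ only on the diagonal. Since the conditional variance of $\sum\hat F_P^*$ is nonnegative,
$$\mathbb E\big[1_{\mathcal A}\operatorname{Var}(S_0\mid\mathcal O)\big]\ge\sum_{P\subset Y_0}\Big(\mathbb E\big[1_{\mathcal A}(F_P^*)^2\big]-\hat{\mathbb E}(\hat F_P^*)^2\Big).\tag{9}$$
By Lemmas 3 and 10, each subtracted term is at most $C\sigma^2$.

Consider a tile in $[-\rho/2,\rho/2)^2$. By Lemma 5, the joint law of $1_{\mathcal A}$ and $\xi|_P$ is within $CM^{-c}$ of a product law whose second marginal is that of $\nu$. Cauchy–Schwarz and Lemma 9(a) give
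$$\mathbb E\big[1_{\mathcal A}(F_P^*)^2\big]\ge\sigma^2\big(\tfrac12V(\sigma)-CM^{-c}\log\sigma\big).$$
For the other tiles, this term is nonnegative. Combining (7)–(9), with $\delta=1/(32K^2)$, we obtain
$$V(4KM\sigma)\le(1-\delta)V(\sigma)+C\log M+CM^{-c}\log\sigma .$$

Given a large power of two $n$, take $M$ comparable to $(\log n)^{1/c}$, and take $\sigma=n/(4KM)$. Then
$$V(n)\le(1-\delta)V(\sigma)+C\log\log n .$$
Induction on $n$ proves the proposition. ∎

## 8. Proof of Theorem 1

Let $r$ be a large integer, and put
$$t=\lfloor\sqrt{\log r}\rfloor,\qquad\lambda=2^t.$$
It suffices to show that $\nu_L(R\ge r^2)\le Ce^{-ct}$ for $r^2\le L\le r^3$. For smaller $L$, the event is empty. It depends only on the heights in $B_{r^2}$, so Lemma 5(a) handles larger $L$ and $\nu$.

For a finite connected set $H\supset B_r$, let $\nu^H$ be the threshold measure on the induced graph $H$ with the single root $0$. Under $\mu$, given $W=H$, the labels in $H$ have law $\nu^H$. Indeed, the only condition on them is that the fire from $0$ burns $H$. All bounds below are uniform in $H$.

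**A test at each scale.** For $\lambda^2\le2^j\le r^{1/3}/2$, tile $[2^j,2^{j+1})\times[0,2^j)$ by $\lambda^2$ squares $Y$ of side $\rho=2^j/\lambda$. Define
$$g_j=2^{-j}\sum_YF_Y^* .$$
By (5) and Lemma 9(c), there is a constant $m_0>0$ such that
$$\nu[g_j]=0,\qquad \nu^H[g_j]=m_0+O(2^{-j}).$$

Proposition 12 gives $\nu[(F_Y^*)^2]\le C\rho^2\log\log r$. By Lemmas 5(a) and 9(a), replacing $\nu$ by $\nu^H$ costs at most $C\lambda^{-c}\rho^2\log r$. So the same bound holds under $\nu^H$.

Using (5), (6) and Lemma 9(b) for the off-diagonal terms, we obtain under both measures
$$\operatorname{Var}g_j\le C(\log\log r+\log\lambda)\le Ct,\qquad |\operatorname{Cov}(g_j,g_{j'})|\le C2^{-|j-j'|}\quad(j\ne j').$$

**Combining scales.** Let $C_0$ be a large integer. There are order $t^2$ available indices $j$. Choose $k\ge ct$ intervals $J_1,\dots,J_k$ of $C_0t$ indices each, separated by gaps of $t$ indices. Put
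$$h_i=\frac1{m_0C_0t}\sum_{j\in J_i}g_j .$$
Under either measure, $\operatorname{Var}h_i\le C/C_0$. By Chebyshev's inequality, we can fix $C_0$ so that
$$\nu(h_i>\tfrac13)\le\tfrac1{10},\qquad\nu^H(h_i<\tfrac23)\le\tfrac1{10}.$$
By repeated use of Lemma 5(b), the law of $(h_1,\dots,h_k)$ under either measure is within $Ck\lambda^{-c}$ of the product of its marginals.

Let $\varphi$ equal $0$ below $1/3$, equal $1$ above $2/3$, and be linear in between. Define
$$\Phi=\varphi\Big(\frac1k\sum_{i=1}^k\varphi(h_i)\Big).$$
A binomial tail bound, together with Lemma 5(a) to pass from $\nu$ to $\nu_L$, gives
$$\nu_L[\Phi]\le Ce^{-ct},\qquad \mu\big[1_{\{W\supset B_r\}}(1-\Phi)\big]\le Ce^{-ct}.\tag{10}$$

**One wave hardly changes the test.** The increment $X_Y$ vanishes unless both $W$ and its complement come within distance one of $Y$. By the forest description of $W$ and (T2)(a), this has probability at most $C\lambda^{-c}$. Cauchy–Schwarz, $\tau$-invariance and Lemma 9(a) give
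$$\mu[X_Y^2]\le C\lambda^{-c}\rho^2\log r.$$
By Proposition 11,
$$\mu\big[(g_j\circ\tau-g_j)^2\big]=4^{-j}\sum_Y\mu[X_Y^2]\le C\lambda^{-c}\log r .$$
Since $\varphi$ is Lipschitz, it follows that
$$\mu\big[\,|\Phi\circ\tau-\Phi|\,\big]\le Ce^{-ct}.\tag{11}$$

**Large waves cover $B_r$.** Call $W$ *thin* if it reaches distance $r^2$ but does not contain $B_r$.

Identifying vertices decreases the uniform tree stochastically [LP]. So the two-root forest can be coupled with $T$ so that it equals $T$ minus one edge of the path from $0$ to $s$. Then $W$ is the past of the tail of that edge.

By (T2), with probability $1-Cr^{-c}$, the box $B_r$ is connected in $T\cap B_{r^{3/2}}$, and the past of $B_{r^{3/2}}$ lies in $B_{r^2-1}$. On this event, $W\not\supset B_r$ forces the deleted edge to lie in $B_{r^{3/2}}$, and so $W\subset B_{r^2-1}$. Hence
$$\mu(W\text{ is thin})\le Cr^{-c}.\tag{12}$$

**Conclusion.** Put
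$$f=|\Phi\circ\tau-\Phi|+1_{\{W\supset B_r\}}(1-\Phi)+1_{\{W\text{ is thin}\}}.$$
If $R\ge r^2$, some wave is thin or contains $B_r$. In the second case, telescope $\Phi$ from the start of the avalanche to that wave. In both cases,
$$1_{\{R\ge r^2\}}\le\Phi(\xi_0)+\sum_{i<N}f(\xi_i).$$
By (1) and (10)–(12),
$$\nu_L(R\ge r^2)\le C(\log r)e^{-ct}\le C'e^{-c't}.\qquad∎$$

## 9. Proof of Theorem 2

Fix $2\le m\le L$. Let $\omega_m$ be the hitting distribution of $\{z:|z|=m\}$ for simple random walk from $0$. Put
$$N_m=\sum_z\omega_m(z)\big(u(0)-u(z)\big).$$
Each site topples at most once per wave, so $0\le N_m\le N$. Moreover, $N_m=N$ when $R<m$. Dhar's formula $\nu_L[u(z)]=G_L(0,z)$ [D] gives
$$\nu_L[N_m]=G_{m-1}(0,0)\asymp\log m .$$

By Theorem 1,
$$\nu_L[\min(N,n)]\le C\log m+Cne^{-c\sqrt{\log m}} .$$
Taking $\log m$ to be a large constant times $(\log n)^2$ gives the upper bound for all large $L$.

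For the lower bound, note that $|\Delta u|\le4$, since the initial and final sandpiles are stable. So $u$ has drift at most one per step along the random walk. The expected time to reach distance $m$ is at most $2m^2$. Hence $N_m\le\min(N,2m^2)$, and
$$\nu_L[\min(N,2m^2)]\ge c\log m .$$

For each $m$, the variable $N1_{\{R<m\}}$ depends on finitely many heights. Since Theorem 1 is uniform in $L$, the law of $N$ under $\nu_L$ converges to its law under $\nu$. Both bounds therefore pass to $\nu$.

Markov's inequality gives the tail bound, and hence finite moments of every order below one. The lower bound gives $\sum_n\nu(N\ge n)=\infty$, which proves the remaining assertions. ∎
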